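# Mobility edges of adiabatic and semiclassical quasi-periodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting phase diagram of a periodic Schrödinger operator perturbed by a slowly varying analytic potential with at least two frequencies. Anderson localization gives way to purely absolutely continuous spectrum at the classical thresholds. For the Fröhlich–Spencer–Wittwer operator this extends localization from the bottom of the spectrum to the top of the potential, which is asymptotically sharp. With one slow frequency the classical picture can fail: we disprove a conjecture of Fedotov and Klopp.

## 1. Introduction

Let $V\in L^2_{loc}(\mathbb R)$ be real and 1-periodic. Let $W$ be a nonconstant real-analytic function on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with range $[W_-,W_+]$. We study
$$H_{\alpha,\theta}=H_0+W(\theta+x\alpha),\qquad H_0=-\frac{d^2}{dx^2}+V(x),$$
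on $L^2(\mathbb R)$, in the adiabatic limit $\alpha=\varepsilon\omega$, $\varepsilon\to0$. Its Lyapunov exponent is $L(\alpha,E)$. For $d=1$ this is the operator of Fedotov and Klopp [FK1]. For $V=0$ and $h=\varepsilon$ it is unitarily equivalent to the semiclassical, or large-coupling, operator
$$P_{h,\theta}=-h^2\frac{d^2}{dt^2}+W(\theta+t\omega).$$
The question is whether the classical picture determines the spectral type. *Localized* will mean pure point spectrum with exponentially decaying eigenfunctions.

### Previous results

For analytic potentials with Diophantine frequencies, the spectrum at sufficiently high energy is purely absolutely continuous (Eliasson [E]). At large coupling, Fröhlich, Spencer and Wittwer [FSW] proved localization at low energy for
$$-\frac{d^2}{dx^2}+K^2\big(\cos2\pi x+\cos2\pi(\beta x+\theta)\big).\tag{1}$$
Positive Lyapunov exponents at low energy were obtained by Sorets and Spencer [SS], and for general potentials by Bjerklöv [Bj]. You and Zhou [YZ] studied the coexistence of the two phases. Binder, Kinzebulatov and Voda [BKV] proved localization for almost every frequency, assuming positivity. These results do not locate the transition. For lattice coexistence results see [Bo1, BK].

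For $d=1$, Fedotov and Klopp found alternating spectral types near the bottom of the spectrum [FK2], and mostly absolutely continuous spectrum in the middle of a band [FK3]. In [FK1] they proved positivity of $L$ when $W$ has just two nondegenerate extrema and all real branches of the iso-energy curve are unbounded in the momentum direction ("vertical"). They conjectured that one vertical branch already forces positivity and singular spectrum. They also expected pure point spectrum in the case they treated. Marx and Najar [MN] state the first conjecture as a theorem under additional hypotheses on the bands involved.

The thresholds and the averaging formula below are familiar for slowly oscillating potentials such as $\cos|x|^a$, $0<a<1$ [DHX, SZ]. The difficulty is to prove the formula at *every* energy of an interval, since a set of small measure may carry the whole spectrum.

### Results

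We assume throughout that $|m\cdot\omega|\ge\kappa|m|^{-\tau}$ for $m\in\mathbb Z^d\setminus0$, where $\tau>d$ and $|m|=\sum|m_j|$. Call $\varepsilon\in(0,1]$ *admissible* if $\alpha=\varepsilon\omega$ satisfies
$$\operatorname{dist}(m\cdot\alpha,\mathbb Z)\ge\kappa\varepsilon|m|^{-\tau}\qquad(m\ne0).\tag{D}$$
The non-admissible part of $(0,r)$ has measure $O(r^{2+\tau-d})$. Indeed, only $|m|\ge c/r$ can contribute, and each such $m$ removes measure $O(r^2|m|^{-\tau})$.

Let $T(\lambda)$ be the monodromy matrix of $H_0$, and let $\gamma(\lambda)$ be the logarithm of its spectral radius. Put
$$\bar\gamma(E)=\int_{\mathbb T^d}\gamma(E-W(\theta))\,d\theta .$$
The classically insulating and metallic energies are
$$\mathcal I=\{E: E-W(\mathbb T^d)\not\subset\sigma(H_0)\}=\{\bar\gamma>0\},\qquad \mathcal M=\{E:\max_\theta|\operatorname{tr}T(E-W(\theta))|<2\}.$$
If all gaps of $H_0$ are open, these sets cover $\mathbb R$ except for the thresholds $e_-+W_+$ and $e_++W_-$. Here $[e_-,e_+]$ runs over the bands of length at least $W_+-W_-$.

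Our hypothesis on $W$ holds for every Morse function when $d\ge2$:

**(G)** $d\ge2$, and the critical set of $W$ has dimension at most $d-2$.

**Theorem 1 (phase diagram).** Assume (G). There are a null set $\mathcal N\subset\mathbb R^d$, depending only on $V,W$, and a set $\mathcal X\subset\mathcal I$, finite in each compact subset of $\mathcal I$, with the following properties. Let $J$ be a compact interval and let $\varepsilon$ be admissible.

(a) If $J\subset\mathcal I\setminus\mathcal X$, then $L(\varepsilon\omega,E)\to\bar\gamma(E)>0$ uniformly on $J$ as $\varepsilon\to0$. For small $\varepsilon$ with $\varepsilon\omega\notin\mathcal N$, the operator $H_{\varepsilon\omega,\theta}$ is localized in $J$ for almost every $\theta$.

(b) If $J\subset\mathcal M$, then for small $\varepsilon$ and every $\theta$ the spectrum in $J$ is purely absolutely continuous.

(c) For fixed $V,\omega$, a residual set of $W$ satisfies (G) and has $\mathcal X=\emptyset$. Here $W$ ranges over the real functions holomorphic in a fixed strip and continuous on its closure.

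These statements are not vacuous. By Weyl's criterion, every open interval meeting $\sigma(H_0)+[W_-,W_+]$ meets the spectrum for small $\varepsilon$.

**Theorem 2 (semiclassical mobility edge).** Assume (G), and take $\mathcal X,\mathcal N$ for $V=0$. No admissibility condition is imposed on $h$.

(a) On each compact interval $J\subset(-\infty,W_+)\setminus\mathcal X$, the Lyapunov exponent $\Lambda_h$ of $P_{h,\theta}$ satisfies
$$h\Lambda_h(E)\to\int_{\mathbb T^d}\sqrt{(W-E)_+}\,d\theta\quad\text{uniformly as }h\to0 .$$
For small $h$ with $h\omega\notin\mathcal N$, the operator is localized in $J$ for almost every $\theta$.

(b) Given $\delta>0$, for small $h$ and every $\theta$ the spectrum in $[W_++\delta,\infty)$ is purely absolutely continuous.

(c) If $W=\sum_{j=1}^db_j\cos2\pi\theta_j$ with all $b_j\neq0$, then $\mathcal X=\emptyset$.

In particular, let $\beta$ be Diophantine and $K\ge K_0(\beta,\delta)$. Then (1) has positive Lyapunov exponent at **every** $E\le(2-\delta)K^2$, and purely absolutely continuous spectrum above $(2+\delta)K^2$. It is localized below $(2-\delta)K^2$ for almost every such $(K,\beta,\theta)$.

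**Theorem 3 (the Fedotov–Klopp conjectures).** Let $d=1$.

(a) Under the hypotheses of [FK1], the operator is localized in the interval considered there, for almost every small $\alpha>0$ and almost every $\theta$.

(b) The vertical-branch conjecture is false. There are $V=v\cos2\pi x$, $W=-g\cos2\pi\theta$ and an interval $J$ with the following two properties.

- For each $E\in J$, the interior of $E-W(\mathbb T)$ contains the first band of $H_0$, which is isolated. Thus the iso-energy curve has vertical branches.
- For arbitrarily small irrational $\alpha>0$, the operator $H_{\alpha,\theta}$ has absolutely continuous spectrum in $J$ for every $\theta$.

In this example one end of $E-W(\mathbb T)$ lies inside the second band. A theorem such as that of [MN] must exclude this configuration.

We do not determine the spectral type in shrinking neighbourhoods of the thresholds, or decide whether $\mathcal X$ is ever needed.

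### The idea

A classically allowed interval, or *well*, can cancel the growth of solutions across the adjacent barriers by resonant tunnelling. If its action varies with $\theta$, the intermediate value theorem gives one phase without cancellation in every small ball. Plurisubharmonicity then gives this for most phases, so no connection formulas are needed. Under (G), we show that the action can be independent of $\theta$ only at isolated energies.

The main new arguments are in Sections 3, 4 and 8. Sections 2, 5 and 6 adapt known methods, which we need with particular uniformity.

We use standard Floquet theory. The function $\gamma$ is continuous on $\mathbb C$. The quasi-momentum $k$ (the rotation number of $H_0$) is continuous and nondecreasing on $\mathbb R$, and takes distinct constant values on distinct gaps. It is analytic in the interior of $\sigma(H_0)$. On the spectral side of an *edge* $e\in\partial\sigma(H_0)$, the function $|k(\lambda)-k(e)|$ is $|\lambda-e|^{1/2}$ times a positive analytic function.

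We also use Schnol's theorem: spectrally almost every energy has a nonzero solution with polynomially bounded Cauchy data.

## 2. Uniform estimates

Let $M_n(\theta)$ be the transfer matrix from $0$ to $n$. Put $u_n=n^{-1}\log\|M_n\|$ and $L_n=\int u_n\,d\theta$, so that $L=\lim L_n$.

Let $\varepsilon\to0$ and $E_\varepsilon\to E$. Write $M^{a,b}(\theta)$ for the transfer matrix at energy $E_\varepsilon$ from $\lfloor a/\varepsilon\rfloor$ to $\lfloor b/\varepsilon\rfloor$, and set
$$\lambda_\theta(t)=E-W(\theta+t\omega),\qquad \Gamma^{a,b}(\theta)=\int_a^b\gamma(\lambda_\theta)\,dt,\qquad S^{a,b}(\theta)=\int_a^bk(\lambda_\theta)\,dt .$$
In Sections 2 and 3 we allow $W$ in the operator to be multiplied by a factor tending to 1. By compactness, the following estimates are then locally uniform in the energy and in a coupling constant.

**Lemma 4.** Uniformly for bounded $a<b$, the following hold.

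(i) $\varepsilon\log\|M^{a,b}(\theta)\|\le\Gamma^{a,b}(\theta)+o(1)$, uniformly for $\theta$ in a complex strip.

(ii) Uniformly for real $\theta$, the Prüfer angle of any real solution increases by $\varepsilon^{-1}(S^{a,b}(\theta)+o(1))$ over this interval.

(iii) Suppose that $\lambda_{\theta_0}([a,b])$ lies in a fixed compact subset of a gap. Let $v$ be an expanding unit eigenvector of $T(\lambda_{\theta_0}(a))$. Then $\varepsilon\log|M^{a,b}(\theta)v|\to\Gamma^{a,b}(\theta)$ uniformly for real $\theta$ near $\theta_0$.

*Proof.* Cut the interval into blocks of length $\ell=2^j$. On each block the equation converges to that of $H_0$ at a frozen energy $\lambda$. By Dini's theorem, $\ell^{-1}\log\|T(\lambda)^\ell\|$ decreases to $\gamma(\lambda)$ locally uniformly. The frozen Prüfer increment is $\ell k(\lambda)+O(1)$. Sum over the blocks, let $\varepsilon\to0$, and then let $\ell\to\infty$. This proves (i) and (ii).

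For (iii), use continuous eigenbases of $T(\lambda_\theta(t))$. The one-step matrices become $\pm\operatorname{diag}(e^\gamma,e^{-\gamma})+o(1)$. They preserve the cone $|v_2|\le|v_1|$, and multiply $|v_1|$ there by $e^{\gamma+o(1)}$. ∎

The inverse matrices likewise preserve and expand the complementary cone. So, inside a gap, each solution grows exponentially in at least one direction from each point. We call this the *cone property*.

The next lemma is a form of Cartan's estimate.

**Lemma 5.** If $u\le0$ is continuous and plurisubharmonic on the unit polydisc, then $\|u\|_{L^p([-1/2,1/2]^d)}\le(Cp)^d|u(0)|$ for $p\ge1$.

*Proof.* For $d=1$, the function $-u$ is a nonnegative harmonic function plus a Green potential. Harnack's inequality handles the first term. The Green function satisfies $\|G(\cdot,\zeta)\|_{L^p[-1/2,1/2]}\le Cp\,G(0,\zeta)$. This follows by direct integration if $|\zeta|\le3/4$, and by Harnack's inequality otherwise. Minkowski's inequality handles the potential. For general $d$, apply this in each variable in turn. ∎

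The next two lemmas are versions of results of [BG, GS]. Their constants are locally uniform in $E$ and **independent of $\varepsilon$**.

**Lemma 6.** There are $\nu,s_0>0$ such that, if $\alpha$ satisfies (D) and $s=n\varepsilon\ge s_0$, then
$$\operatorname{mes}\{\theta:|u_n(\theta)-L_n|>s^{-\nu}\}\le e^{-s^\nu}.$$

*Proof.* On a fixed strip, $u_n$ is plurisubharmonic, $0\le u_n\le C$, and $|u_n(z+j\alpha)-u_n(z)|\le C|j|/n$. Put $R=\lceil\sqrt s/\varepsilon\rceil$ and fix an integer $l>\tau+d$. Fourier expansion and (D) give
$$\Big|\frac1R\sum_{0\le j<R}f(\theta+j\alpha)-\int f\Big|\le Cs^{-1/2}\|f\|_{C^l}.\tag{2}$$
Let $r=s^{-1/(2l+2d+2)}$. Convolve $u_n$ with a smooth radial probability density of radius $r$ in $\mathbb C^d$. The result majorizes $u_n$ and has $C^l$ norm $O(r^{-l})$. Also, $y\mapsto\int u_n(\theta+iy)\,d\theta$ is bounded and convex, hence Lipschitz near $0$. Almost invariance and (2) therefore give
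$$u_n(z)\le L_n+Cr\qquad(\max_j|\operatorname{Im}z_j|\le4r).$$

Applying (2) to a bump function shows that orbit segments of length $R$ are $r$-dense. Start one at a point where $u_n\ge L_n$. We can then cover $\mathbb T^d$ by $O(r^{-d})$ cubes of side $4r$ whose centres satisfy $u_n\ge L_n-Cr$. Lemma 5 gives $\|u_n-L_n\|_p\le(Cp)^dr$. Apply Chebyshev's inequality at level $r^{1/2}$ with $p=cr^{-1/(2d)}$. ∎

**Lemma 7.** Given $g>0$, there are $s_1,C$ with the following property. If (D) holds, $n\varepsilon\ge s_1$, $L_n\ge g$ and $L_n-L_{2n}\le g/10$, then
$$|L-2L_{2n}+L_n|\le C/(n\varepsilon).$$

*Proof.* We use the avalanche principle [GS, Proposition 2.2]. Suppose that $A_1,\dots,A_m\in SL_2(\mathbb R)$ satisfy $\|A_j\|\ge\mu>m$ and $\|A_{j+1}A_j\|>\mu^{-1/2}\|A_{j+1}\|\|A_j\|$. Then
$$\Big|\log\|A_m\cdots A_1\|+\sum_{j=2}^{m-1}\log\|A_j\|-\sum_{j=1}^{m-1}\log\|A_{j+1}A_j\|\Big|\le Cm/\mu .$$

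Assume only $L_n\ge g/2$ and $L_n-L_{2n}\le g/10$. Put $s=n\varepsilon$ and take $m=\lceil s\rceil$ or $2\lceil s\rceil$. By Lemma 6, the principle applies to $m$ blocks of length $n$, with $\mu=e^{0.45gn}$, outside a set of measure $2me^{-s^\nu}$. Integration gives $|L_{mn}-2L_{2n}+L_n|\le C/s$.

Thus, at the scale $n'=\lceil s\rceil n$, we have $L_{n'}-L_{2n'}\le C/s$, and the quantity $2L_{2n}-L_n$ has changed by at most $C/s$. Initially this quantity is at least $0.8g$, and $s$ is at least squared at each step. So we may iterate indefinitely and sum the errors. ∎

## 3. A criterion for the Lyapunov asymptotics

Let $E\in\mathcal I$. A *well* is a component $[p,q]$ of $\{t:\lambda_\theta(t)\in\sigma(H_0)\}$. The linear flow is minimal, so wells have bounded length, locally uniformly in $E\in\mathcal I$.

A well is *regular* if $p<q$, $\lambda_\theta'(p)\lambda_\theta'(q)\ne0$, and $\lambda_\theta((p,q))$ lies in the interior of $\sigma(H_0)$. Regular wells persist under small changes of $\theta$, $E$ and $W$.

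The *action* of a regular well is $S^{a,b}$, where $a<p$, $b>q$, and $[a,b]$ meets no other well. Changing $a,b$ only adds a constant. A regular well is *rigid* if its action, at fixed $E$, is constant in a neighbourhood of $\theta$. Define
$$\mathcal X=\{E\in\mathcal I:\text{ some phase has a rigid well}\}.$$

**Proposition 8.** Let $d\ge1$ and $E\in\mathcal I\setminus\mathcal X$. Suppose that for almost every $\theta$ all wells are regular. Then $L(\varepsilon\omega,E_\varepsilon)\to\bar\gamma(E)$ whenever $E_\varepsilon\to E$ and $\varepsilon\to0$ through admissible values.

*Proof.* Call $[a,b]$ *full* on an open set $U$ of phases if $F_\varepsilon=\varepsilon\log\|M^{a,b}\|$ tends to $\Gamma^{a,b}$ locally in measure on $U$.

*Step 1: one well.* Suppose that, for all $\theta\in U$, the interval $[a,b]$ meets exactly one well, which is regular and lies in $(a,b)$. We show that $[a,b]$ is full.

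Fix $\theta_0\in U$ and $\eta>0$. Choose $a<a'<p$ and $q<b'<b$ with $\Gamma^{a',b'}(\theta_0)<\eta$. Let $v$ and $v'$ be expanding unit eigenvectors of $T(\lambda_{\theta_0}(a))$ and $T(\lambda_{\theta_0}(b'))$.

On any small ball about $\theta_0$, the function $S^{a,b'}$ is nonconstant. By Lemma 4(ii), the continuous lifted angle of $M^{a,b'}(\theta)v$ varies there by at least $c/\varepsilon$. So at some point $\theta_\varepsilon$ of the ball this vector is parallel to $v'$.

Apply Lemma 4(iii) on $[a,a']$ and $[b',b]$. On $[a',b']$ apply Lemma 4(i), using $\|B^{-1}\|=\|B\|$ in $SL_2$. At $\theta_\varepsilon$ we obtain
$$F_\varepsilon\ge\Gamma^{a,a'}-\Gamma^{a',b'}+\Gamma^{b',b}-o(1)\ge\Gamma^{a,b}-2\eta-o(1).$$
A diagonal choice gives $\theta_\varepsilon\to\theta_0$ with $F_\varepsilon(\theta_\varepsilon)\to\Gamma^{a,b}(\theta_0)$.

Let $\varpi$ be a modulus of continuity of $\Gamma^{a,b}$ on the complex strip. On the polydisc of radius $r$ about $\theta_\varepsilon$, Lemma 4(i) gives $F_\varepsilon\le F_\varepsilon(\theta_\varepsilon)+\varpi(r)+o(1)$. By Lemma 5, the mean of $|F_\varepsilon-\Gamma^{a,b}|$ over the real cube of side $r$ centred at $\theta_0$ is at most $C\varpi(r)+o(1)$. Cover any compact subset of $U$ by a grid of such cubes and let $r\to0$. This proves fullness.

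*Step 2: gluing.* For $A,B,C\in SL_2(\mathbb R)$,
$$\|B\|\,\|CBA\|\ge\|CB\|\,\|BA\|-4\|A\|\,\|C\|.\tag{3}$$
To see this, write $B=B_1+B_2$ with $B_1$ of rank one, $\|B_1\|=\|B\|$ and $\|B_2\|=\|B\|^{-1}$. Then use $\|B_1\|\|CB_1A\|=\|CB_1\|\|B_1A\|$.

Suppose that $a<b<b'<c$, that $[a,b']$ and $[b,c]$ are full, and that $\Gamma^{b,b'}>0$. Apply (3) with $A=M^{a,b}$, $B=M^{b,b'}$ and $C=M^{b',c}$. By Lemma 4(i), the subtracted term is exponentially smaller than the first. Hence $[a,c]$ is full.

Subintervals of full intervals are full, by submultiplicativity and Lemma 4(i). Intervals meeting no well are full by Lemma 4(iii).

*Step 3: infinite length.* Fix $s>0$. For almost every $\theta_0$, either $[0,s]$ meets no well, or it is covered by a finite chain of intervals as in Step 1 that overlap inside gaps. So $[0,s]$ is full near almost every phase. Bounded convergence gives $L_n\to\bar\gamma(E)$ whenever $n\varepsilon\to s$.

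Apply this to $n=\lfloor s/\varepsilon\rfloor$ and to $2n$. For large $s$, Lemma 7 gives $\limsup|L-\bar\gamma(E)|\le C/s$. Let $s\to\infty$. ∎

## 4. Rigid wells are rare

We have
$$\omega\cdot\nabla_\theta S^{a,b}=k(\lambda_\theta(b))-k(\lambda_\theta(a)).$$
Thus a well joining two different gaps is never rigid. This explains the role of the vertical branches in [FK1].

So both ends of a rigid well lie at the same edge $e$. We may assume that $e$ is a lower edge. For an upper edge, replace $W,E,k(\lambda)$ by $-W,-E,-k(-\lambda)$. With $u=E-e$ and $w_\theta(t)=W(\theta+t\omega)$, the action is, up to a constant,
$$S(\theta,u)=\int_p^q\big(k(e+u-w_\theta(t))-k(e)\big)\,dt .$$
It is analytic in all parameters while the well remains regular. Indeed, the substitution $t=p+(q-p)y$ makes the integrand $\sqrt{y(1-y)}$ times an analytic function.

**Lemma 9.** Assume (G). For each $E\in\mathcal I$, almost every phase has only regular wells. Moreover, $\mathcal X\cap J$ is finite for every compact interval $J\subset\mathcal I$.

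*Proof.* By (G), the set $Z$ of phases whose orbit meets a critical point of $W$ is null. Fix an edge $e$. Away from critical points, $\{(\theta,t):\lambda_\theta(t)=e\}$ is a $d$-dimensional manifold. Its projection to $\theta$ is singular exactly where $\lambda_\theta'(t)=0$. By Sard's theorem, almost every orbit crosses all edges transversally. This proves the first assertion.

On compact intervals $k$ is subanalytic, because $2\cos k=\operatorname{tr}T$ on the bands. Parameter integrals of bounded globally subanalytic functions are definable in $\mathbb R_{an,\exp}$ [CM], and this structure is o-minimal [DMM]. Wells have bounded length, so $\mathcal X\cap J$ is defined by a first-order formula in such functions and integrals. It is therefore a finite union of points and intervals.

Suppose that it contains an interval. Regular wells with both ends at one edge are covered by countably many parameter boxes on which $S$ is analytic. One box then contains rigid wells for uncountably many energies. On that box, analyticity gives $\nabla_\theta S\equiv0$.

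Fix a value $u_0$ in this box. Let $c(\theta)<u_0$ be the largest critical value of $w_\theta$ in the well, and let $t(\theta)$ be the first critical point attaining it. These functions are subanalytic, hence $C^1$ on some smaller ball $U$. As $u$ decreases from $u_0$, the well stays regular while $u>c(\theta)$. By analytic continuation,
$$\nabla_\theta S=0\quad\text{on }\{\theta\in U,\ c(\theta)<u<u_0\}.$$

Choose $\theta_1\in U\setminus Z$. Since $t(\theta_1)$ is critical for $w_{\theta_1}$,
$$\nabla c(\theta_1)=\nabla W(\theta_1+t(\theta_1)\omega)\ne0 .$$
Put $c_1=c(\theta_1)$, and move slightly in the direction $-\nabla c$ to a point $\theta_2$. Then $c(\theta_2)<c_1$, and $S(\theta_1,u)=S(\theta_2,u)$ for $c_1<u<u_0$. Consequently $S(\theta_1,u)$ has a positive limit and a bounded derivative as $u\downarrow c_1$.

If $c_1$ is the minimum of $w_{\theta_1}$ in the well, then $S(\theta_1,u)\to0$, a contradiction. Otherwise the part of the well where $w_{\theta_1}\le c_1$ is a nondegenerate interval containing $t(\theta_1)$. On at least one side of that point,
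$$0<c_1-w_{\theta_1}(t)\le C(t-t(\theta_1))^2 .$$
Since $k'\ge0$, and $k'(e+y)\ge cy^{-1/2}$ for small $y>0$, Fatou's lemma gives
$$\partial_uS(\theta_1,u)=\int_p^qk'(e+u-w_{\theta_1})\,dt\to\infty .$$
This is again a contradiction. ∎

**Proof of Theorem 1(c).** Morse functions are open and dense. Consider a product neighbourhood of $(W,E,\theta)$ on which a regular well with both ends at one edge persists. Choose phases $\theta_1,\theta_2,\theta_3$ in it, on three different orbits. By analyticity, rigidity anywhere in this neighbourhood implies
$$\Phi(W,E):=\big(S(\theta_1)-S(\theta_3),\ S(\theta_2)-S(\theta_3)\big)=0 .$$

The derivative of $S$ in a direction $f$ is $-\int_p^qk'(\lambda_\theta)f(\theta+t\omega)\,dt$. Choose trigonometric polynomials $f_1,f_2$ with $f_i$ close to $\delta_{ij}$ on the segment $\theta_j+[a,b]\omega$. After shrinking the neighbourhood of $(W,E)$, the derivative of $\Phi$ along $f_1,f_2$ is invertible.

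For each $W$ there, the equation $\Phi(W+s_1f_1+s_2f_2,E)=0$ thus defines a curve, whose projection to the $(s_1,s_2)$-plane is null. So the set of $W$ for which $\Phi(W,\cdot)$ has a zero in a given compact interval is relatively closed and nowhere dense. Countably many such neighbourhoods suffice. ∎

**Proof of Theorem 2(c).** Rescale $t$, and reorder and reflect the coordinates, so that the angular frequencies are $1=\omega_1>\dots>\omega_d=\beta>0$. Varying only the last phase, write
$$Q(t,s)=E-W=f(t)-b\cos\phi,\qquad\phi=\beta t+s .$$
Here $f$ has frequencies among $0,\pm\omega_1,\dots,\pm\omega_{d-1}$, with nonzero coefficients at $\pm1$. Twice the action is the period $I(s)=\oint\sqrt Q\,dt$ around the well. Suppose that $I$ is locally a nonzero constant. We continue it to $\operatorname{Im}s\to+\infty$.

*Continuation.* A multiple zero of $Q(\cdot,s)$ satisfies $f^2+f'^2/\beta^2=b^2$. The coefficient of $e^{2it}$ shows that this is not an identity. So multiple zeros occur for only countably many $s$. Choose a vertical ray that starts in the interval of constancy and avoids these values.

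For bounded $s$, the zeros lie in a horizontal strip. The real translates of $Q(\cdot,s)$ form a normal family with no identically zero limit. Hence the number of zeros in a unit disc is bounded, and $|Q|$ is bounded below at any fixed distance from the zeros. By Rouché's theorem, locally in $s$ the zeros stay in fixed disjoint bounded sets, finitely many in each. Their motion along the ray therefore extends to an isotopy of the plane. Moving the contour by this isotopy continues $I$ along the ray.

*Asymptotics.* Write
$$Q=-\tfrac b2e^{-i\phi}(1+X),\qquad X=e^{2i\phi}-\tfrac2be^{i\phi}f(t).$$
Put $z_\pm=s/(1\mp\beta)$. In the coordinates $t=\pm z_\pm+\zeta$ we have $\phi=z_\pm+\beta\zeta$, and
$$X=e^{2iz_\pm}e^{2i\beta\zeta}+\sum_\xi c_\xi e^{i(1\pm\xi)z_\pm}e^{i(\beta+\xi)\zeta},$$
where $\xi$ runs over the frequencies of $f$. The term $\xi=\mp1$ is independent of $s$. Every other term carries a small factor $e^{i\mu z_\pm}$, with $\mu>0$ in the group $\mathcal G=\mathbb Z\omega_1+\dots+\mathbb Z\omega_{d-1}$.

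Take $C$ large and then $\operatorname{Im}s$ large. The moduli of the terms of $X$ sum to less than $1/2$ on both edges of the strip
$$\Pi=\{-\operatorname{Im}z_-+C\le\operatorname{Im}t\le\operatorname{Im}z_+-C\}.$$
By convexity the same holds throughout $\Pi$. Above and below $\Pi$, the zeros of $Q$ stay in small fixed discs about the zeros of $1+c_{\mp1}e^{i(\beta\mp1)\zeta}$. From now on we may therefore keep the finitely many arcs of the contour outside $\Pi$ fixed in the respective $\zeta$-coordinates, and join them through $\Pi$.

In $\Pi$, the binomial series expands $\sqrt Q$ in terms $e^{i((n-1/2)\phi+\xi t)}$, where now $\xi$ is a sum of at most $n$ frequencies of $f$. The series converges geometrically, and the Diophantine condition gives $|(n-\frac12)\beta+\xi|\ge c(n+1)^{-\tau}$. So it has a termwise primitive, which evaluates the joining arcs at their endpoints. Altogether,
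$$I(s)=e^{-iz_+/2}F_++e^{-iz_-/2}F_- ,$$
where $F_\pm$ is a convergent power series in the finitely many small factors $e^{i\mu z_\pm}$.

Rational independence gives $1/2\notin\mathcal G$, so this expansion has no constant term. Along the ray, $I$ is thus a finite sum of growing exponentials plus $o(1)$. It is either unbounded or tends to zero, a contradiction. ∎

## 5. From positivity to localization

We use the method of Bourgain and Goldstein [BG]. The continuum theorem of [BKV] assumes analytic $V$ and positivity for all frequencies in a Diophantine class, so we prove the version we need.

**Proposition 10.** Let $d\ge1$. There is a null set $\mathcal N\subset\mathbb R^d$ such that, for $\alpha\notin\mathcal N$ and almost every $\theta$, the operator $H_{\alpha,\theta}$ is localized in $\{E:L(\alpha,E)>0\}$.

*Proof.* We use the following facts about semialgebraic sets of degree $D$ in a fixed number of variables [Bo2, Chapter 9].

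- Eliminating a fixed number of quantifiers gives degree at most $D^C$, and there are at most $D^C$ components.
- The boundary of such a subset of $[0,1]^d$ meets at most $D^C\rho^{1-d}$ cubes of a grid of side $\rho$.
- (Lemma 9.9 there.) Let $\mathcal S\subset[0,1]^d\times[0,1]^d$ have measure less than $\eta$, with $\log D\ll\log(1/\eta)$, and let $\delta>\eta^{1/(2d)}$. Then $\mathcal S=\mathcal S_1\cup\mathcal S_2$, where the projection of $\mathcal S_1$ to the first factor has measure at most $D^C\delta$. Moreover, $\operatorname{mes}_d(\mathcal S_2\cap P)\le D^C\delta^{-1}\eta^{1/(2d)}$ for every $d$-plane $P$ onto which the first $d$ coordinate vectors project with length less than $\delta/100$.

Fix a unit cube $Q\subset\mathbb R^d$, a compact interval $J$, and $g,\kappa,N_0>0$. Let $\mathcal P$ consist of the $(\alpha,E)\in Q\times J$ such that (D) holds with $\varepsilon=1$, $\tau=d+1$, and $2L_{2N}-L_N\ge3g$ for all $N\ge N_0$. By taking countable unions, it suffices to treat $\mathcal P$. Below, $N$ is large.

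*Bad phases.* Put
$$f_N(\alpha,E,\theta)=\min_{|v|=1}\big(|M_Nv|+|M_{-N}v|\big).$$
For $A,B\in SL_2(\mathbb R)$ and a unit vector $v$, inserting the projections onto $v$ and $v^\perp$ gives
$$\|AB\|\le|Av|\,\|B\|+\|A\|\,|B^{-1}v| .$$
So on $\mathcal P$, Lemma 6 gives $f_N\ge e^{2gN}$ outside a set of phases of measure $3e^{-N^\nu}$.

The matrices $M_{\pm N}$ are holomorphic and bounded by $e^{CN}$ in a $c/N$-neighbourhood of $Q\times J\times[0,1]^d$. Replace their entries by Chebyshev approximations of degree $O(N^3)$. This gives a semialgebraic function $\tilde f_N$ with $|\tilde f_N-f_N|\le1$. Set
$$B_N(\alpha,E)=\{\theta:\tilde f_N\le e^{gN}\},\qquad B_N^+(\alpha,E)=\{\theta:\tilde f_N\le e^{gN}+3\}.$$
Then $B_N(\alpha,E')\subset B_N^+(\alpha,E)$ whenever $|E-E'|\le e^{-N^2}$.

Let $\mathcal P_N$ be the set of $(\alpha,E)$ for which $B_N^+$ contains no cube of side $\rho_N=e^{-N^\nu/(2d)}$. It contains $\mathcal P$ and is semialgebraic of degree $N^C$. On it, $\operatorname{mes}B_N^+\le N^C\rho_N$.

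*Eliminating the energy.* Let $N'=N^{\lceil3/\nu\rceil}$ and
$$\mathcal E(\alpha,\theta)=\{E:(\alpha,E)\in\mathcal P_N\cap\mathcal P_{N'},\ \theta\in B_{N'}(\alpha,E)\}.$$
By Fubini's theorem, outside a set of $(\alpha,\theta)$ of measure $e^{-N^2}$, this set has measure at most $e^{-N^2}$. It then consists of at most $N^C$ intervals of at most that length. Consider
$$\mathcal S_\theta=\{(\alpha,\theta'):\theta'\in B_N(\alpha,E)\text{ for some }E\in\mathcal E(\alpha,\theta)\}.$$
This set has degree $N^C$. Choosing one energy in each interval shows that its average measure is at most $e^{-N^2}+N^C\rho_N$. So its measure is less than $\eta=e^{-N^{\nu/2}}$, except for a set of $\theta$ of measure $\eta$.

Let $R=N^b$, and apply the third fact with $\delta=200/R$ to the graphs $\alpha\mapsto\theta+n\alpha\bmod\mathbb Z^d$. The set of $\alpha$ such that $(\alpha,\theta+n\alpha)\in\mathcal S_\theta$ for some $R\le|n|\le4R$ has measure at most
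$$N^C/R+N^CR^{d+2}\eta^{1/(2d)}.$$
For large fixed $b$ this is summable in $N$. By the Borel–Cantelli lemma, for almost every $(\alpha,\theta)$ no such $n$ exists once $N$ is large.

*Decay.* Fix such a pair. Let $(\alpha,E)\in\mathcal P$, and let $v_n$ be the Cauchy data of a nonzero real polynomially bounded solution. Then $\theta\in B_{N'}(\alpha,E)$ for large $N$, so $E\in\mathcal E(\alpha,\theta)$. Hence
$$(e^{gN}-1)|v_n|\le|v_{n-N}|+|v_{n+N}|\qquad(R\le|n|\le4R).$$
Iterating $\lfloor R/N\rfloor$ times gives $|v_n|\le e^{-g|n|/4}$ for $2R\le|n|\le3R$. These ranges cover all large $|n|$. Schnol's theorem and Fubini's theorem finish the proof. ∎

## 6. Absolutely continuous spectrum

We combine an adiabatic normal form (compare [BK]), Eliasson's KAM scheme [E], and a summation over resonances as in Avila [A].

**Proposition 11.** Let $U$ be real-analytic on $\mathbb T\times\mathbb T^d$. Let $A_0(\theta,E)$ be the monodromy matrix of $H_0+U(x,\theta)$, and suppose that $|\operatorname{tr}A_0|\le2-c_0$ on $\mathbb T^d\times J$, with $c_0>0$ and $J$ a compact interval. For small admissible $\varepsilon$ and every $\theta$, the operator $H_0+U(x,\theta+x\varepsilon\omega)$ is purely absolutely continuous in $J$.

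The required smallness depends only on $V,\omega,\kappa,\tau,c_0$, a strip of analyticity, and a bound for $U-E$ on that strip.

*Proof.* Let $A(\theta)=A_0(\theta,E)+O(\varepsilon)$ be the one-step transfer matrix. Conjugation by $B$ means passing to $B(\theta+\alpha)^{-1}A(\theta)B(\theta)$. Write $R_\phi$ for rotation by $\phi$, and $\|\cdot\|_r$ for the supremum norm on $\max_j|\operatorname{Im}\theta_j|<r$.

*Step 1: normal form.* Since $A_0$ is elliptic, $A_0=PR_\phi P^{-1}$ with $P,\phi$ real-analytic on $\mathbb T^d$ and $|e^{2i\phi}-1|\ge c$. Conjugation by $P$ gives $R_\phi e^F$ with $F=O(\varepsilon)$.

Suppose that $F=O(\varepsilon^l)$, and let $F^s$ be its symmetric part. As $e^{2i\phi}\ne1$, the equation $R_{-\phi}YR_\phi-Y=F^s$ has a symmetric traceless solution $Y=O(\varepsilon^l)$. On a smaller strip, $Y(\theta+\alpha)-Y(\theta)=O(\varepsilon^{l+1})$. Conjugate by $e^Y$ and absorb the antisymmetric part of $F$ into $\phi$. The new error is $O(\varepsilon^{l+1})$. Repeat until it is $O(\varepsilon^{D+1})$, where $D=D(d,\tau)$ is large.

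By (D), the equation $\psi(\theta+\alpha)-\psi(\theta)=\phi-\int\phi$ has a real-analytic solution that is $O(1/\varepsilon)$ on a fixed strip. Thus $R_\psi$ is bounded on the strip of width $\varepsilon$. Conjugation by $R_\psi$ gives $C_0e^{F_0}$, where $C_0$ is a constant rotation and $\|F_0\|_\varepsilon\le\varepsilon^D$.

*Step 2: iteration.* Set
$$\eta_j=\varepsilon^{D(5/4)^j},\qquad r_j=200^{-j}\varepsilon,\qquad N_j=r_j^{-1}\log(1/\eta_j),\qquad\delta_j=\eta_j^{1/20}.$$
For $D$ large and $\varepsilon$ small, every factor $CN_j^{C(d,\tau)}$ below is at most $\eta_j^{-1/100}$. We construct successive conjugates $C_je^{F_j}$ with $C_j$ constant, $\|C_j\|\le2$ and $\|F_j\|_{r_j}\le\eta_j$.

Let $\zeta^{\pm1}$ be the eigenvalues of $C_j$. Call step $j$ *resonant* if $|e^{2\pi im\cdot\alpha}-\zeta^{\pm2}|<\delta_j$ for some sign and some $0<|m|\le N_j$.

In that case (D) forces $C_j$ to be elliptic, with $|\zeta^2-1|\ge cN_j^{-\tau-1}$. Hence $C_j=PR_\rho P^{-1}$ with $\|P\|^2\le CN_j^{\tau+1}$. With a suitable sign of $m$, conjugate by $PR_{\pi m\cdot\theta}$. The constant becomes a rotation within $\delta_j$ of $\pm I$. The error is still $\mathbb Z^d$-periodic, and on the strip of width $r_j/100$ it is at most
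$$\|P\|^2e^{2\pi N_jr_j/100}\eta_j\le\eta_j^{0.9}.$$
By (D), the new constant has no resonance with $0<|m|\le100N_j$.

In either case we now have $Ce^F$, with $\|F\|_r\le\eta_j^{0.9}$ and no resonance up to order $N$. Here $(r,N)$ is $(r_j,N_j)$ or $(r_j/100,100N_j)$. Solve
$$C^{-1}Y(\theta+\alpha)C-Y(\theta)=\sum_{0<|m|\le N}\hat F(m)e^{2\pi im\cdot\theta}.$$
Each mode involves a bounded $3\times3$ matrix with determinant at least $\delta_j^3$ in modulus. So $\|Y\|_{r/2}=O(r^{-d}\eta_j^{3/4})$. On the same strip the omitted Fourier tail is $O(r^{-d}\eta_j^{1.9})$. Conjugation by $e^Y$ gives the constant $C_{j+1}=Ce^{\hat F(0)}$ and an error $O(r^{-2d}\eta_j^{3/2})\le\eta_{j+1}$. The bound $\|C_j\|\le2$ persists because $\sum\eta_j^{0.9}$ is small.

From now on $\varepsilon$ is fixed, and constants may depend on it. The accumulated conjugations are $2\mathbb Z^d$-periodic. Their $C^1$ norms on $\mathbb R^d$ are at most $e^{C(j+1)^2}$, uniformly in $E$.

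*Step 3: a bound for the spectral measure.* Fix $\theta$. Let $M(x,E)$ be the transfer matrix from $0$ to $x$, with first row $(\psi_1,\psi_2)$. Let $\mu$ be the trace of the corresponding matrix spectral measure. Suppose that $\|M(x,E)\|\le G$ on $[0,X]$, with $X\ge1$. We claim that
$$\mu\{E':|E'-E|\le c/(G^6X)\}\le CG^6/X .\tag{4}$$

Variation of constants gives $\|M(x,E')-M(x,E)\|\le CG^3X|E'-E|$ when $|E'-E|\le1/(G^2X)$. For these $E'$, every solution with unit initial data has $\int_0^X\psi^2\ge cX/G^2$. Hence, on the interval in (4), the matrix
$$\Big(\int_0^X\psi_a(x,E)\psi_b(x,E')\,dx\Big)_{a,b}$$
has least singular value at least $cX/G^2$. Parseval's identity for the two functions $\psi_a(\cdot,E)1_{[0,X]}$ now gives (4).

*Step 4: infinitely many resonances.* Let $\mathcal R_j\subset J$ be the set of energies resonant at step $j$, with $j$ large. Put $\xi=\delta_j^{1/(4d)}$ and $G=e^{Cj^2}$. By Dirichlet's approximation theorem, there is an even $q\le2\delta_j^{-1/4}$ with $\operatorname{dist}(q\alpha,2\mathbb Z^d)\le C\xi$.

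For $E\in\mathcal R_j$ the cocycle has been conjugated to $\pm I+O(\delta_j)$. Therefore
$$\|M(x,E)\|\le G\quad(0\le x\le1/\delta_j),\qquad\|M(q,E)-I\|\le G\xi .$$
The Prüfer angle of $\psi_2$ at $q$ is within $CG\xi$ of $\pi\mathbb Z$. Its energy derivative is $\int_0^q\psi_2^2\,dx\big/(\psi_2(q)^2+\psi_2'(q)^2)$, which is at least $cq/G^4$ within distance $1/(G^2q)$ of $E$. So $E$ lies within $CG^5\xi/q$ of a Dirichlet eigenvalue on $[0,q]$.

There are $O(q)$ such eigenvalues near $J$. Apply (4), with $X=cq/(G^{11}\xi)\in[1,1/\delta_j]$, at one point of $\mathcal R_j$ near each relevant eigenvalue. The outer $\mu$-measure of $\mathcal R_j$ is then at most $CG^{17}\xi$, which is summable in $j$. Thus $\mu$-almost every energy has finitely many resonances.

*Step 5: finitely many resonances.* For such an energy the conjugations converge uniformly, and the cocycle is conjugate to a constant $C_\infty$.

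If $C_\infty$ is hyperbolic, there is no nonzero polynomially bounded solution. These energies are $\mu$-null.

If $C_\infty$ is parabolic, there is no $L^2$ solution. There is, however, a nonzero almost periodic solution with bounded derivative and frequencies in $\pi(\mathbb Z+\alpha\cdot\mathbb Z^d)$. By the Wronskian identity, such solutions for different energies are orthogonal in the mean. They lie in a separable space, so these energies are countable. They are not eigenvalues, and so are $\mu$-null.

Otherwise all solutions are bounded. Then (4) shows that the upper derivative of $\mu$ at $E$ is finite. The singular part of $\mu$ gives such points no mass. ∎

## 7. Proofs of Theorems 1, 2 and 3(a)

Theorem 1(a) follows from Lemma 9, Propositions 8 and 10, and compactness of $J$. Theorem 1(b) is a case of Proposition 11. Parts (c) of Theorems 1 and 2 were proved in Section 4.

For Theorem 2, the substitution $t=\ell hx$ turns $\ell^2P_{h,\theta}$ into
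$$-\frac{d^2}{dx^2}+\ell^2W(\theta+x\ell h\omega).$$
Admissible numbers have density one at $0$, so we can choose $\ell=\ell(h)\to1$ with $\ell h$ admissible. For $V=0$ and real $\lambda$ we have $\gamma(\lambda)=\sqrt{(-\lambda)_+}$. Proposition 8 therefore gives the asymptotics in (a). Proposition 10, applied with $\ell=1$, gives localization.

For (b), let $E_0\ge W_++\delta$. Choose $\ell$ with $1\le\ell^2(E_0-W_-)\le4$ and $\ell h$ admissible. Since $\ell\le2\delta^{-1/2}$, this is possible for small $h$, uniformly in $E_0$. The function $\ell^2(E_0-W)$ is uniformly bounded on a fixed strip, and on $\mathbb T^d$ its values lie in $[c_\delta,4]\subset(0,\pi^2)$. Proposition 11 applies near $E_0$, with a threshold for $h$ independent of $E_0$.

Finally, [FK1, Theorem 1.1] states that, under the hypotheses made there, $L>0$ throughout the interval for all small irrational $\alpha$. Proposition 10 gives Theorem 3(a). ∎

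## 8. The counterexample: proof of Theorem 3(b)

We find periodic operators with $\alpha=1/q$ whose monodromy is elliptic at every phase. We then apply Proposition 11 near $1/q$.

### Step 1: parameters

Let $V=v\cos2\pi x$ and $W=-g\cos2\pi\theta$. For $v=0$ and $E=g=9\pi^2/8$, we have $E-W(\theta)=(\frac{3\pi}2\cos\pi\theta)^2$. Hence, for a small fixed $y>0$,
$$\int_0^1\gamma(E-W(t+iy))\,dt=3\sinh\pi y<4\pi y .$$
For small $v>0$ the first gap is open, and the first two bands are close to $[0,\pi^2]$ and $[\pi^2,4\pi^2]$. By continuity we can fix $v>0$, $c_0>0$, $t_1\in(0,1/2)$ and an open box $J\times G$ on whose closure the following hold.

- The integral above is at most $4\pi y-2c_0$.
- $E-g$ lies below $\sigma(H_0)$.
- $E-W(t_1)$ lies in the first gap.
- $E+g$ lies inside the second band.

The arcs $I_-=[-\frac12,-t_1]$, $I_0=[-t_1,t_1]$ and $I_+=[t_1,\frac12]$ each contain one well. The outer wells cross the first band, and give the vertical branches.

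For $\alpha=1/q$, the function $\Delta(\theta)=\operatorname{tr}M_q(\theta)$ is even and $1/q$-periodic. Estimate its Fourier coefficients by Lemma 4(i) on $\operatorname{Im}\theta=y$. Uniformly for real $\theta$ and $(E,g)\in J\times G$, this gives
$$\Delta(\theta)=a_0+a_1\cos2\pi q\theta+O(e^{-c_0q}).\tag{5}$$

**Claim.** For all large $q$, any given nonempty open subset of $J\times G$ contains a point at which $\max_\theta|\Delta(\theta)|<1$.

### Step 2: the separate wells

For $i\in\{-,0,+\}$, choose a smooth nondecreasing function $\chi_i$ on $\mathbb R$ that is the identity near $I_i$, is constant near $\pm\infty$, and has range in a small neighbourhood of $I_i$. Arrange that $\chi_-(t)=-\chi_+(-t)$. For $|\theta|\le1/q$ put
$$H^{(i)}=H_0+W(\chi_i(\theta+x/q)).$$
Its spectrum in $J$ consists of simple eigenvalues, smooth in $(g,\theta)$. By Weyl's criterion they become dense in $J$ as $q\to\infty$. By the cone property, normalized eigenfunctions and their derivatives are exponentially small in $q$ outside any fixed neighbourhood of the well in the slow variable.

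Now $\cos2\pi t>\cos2\pi t_1$ on the middle well, and the reverse inequality holds on the outer wells. Also $W'>0$ on the right well. The Feynman–Hellmann formula therefore shows that any eigenvalue branches $\mathcal E_i(g,\theta)$ have bounded first derivatives and satisfy
$$\partial_g(\mathcal E_+-\mathcal E_0)\ge c,\qquad\partial_\theta\mathcal E_+\ge c .\tag{6}$$
By reflection, $\mathcal E_-(g,\theta)=\mathcal E_+(g,-\theta)$ is an eigenvalue of $H^{(-)}$.

Next, for each $\delta>0$ and large $q$, the eigenvalues in $J$ of any one $H^{(i)}$ are at least $e^{-\delta q}$ apart. Suppose otherwise. Two orthonormal eigenfunctions $\psi,\tilde\psi$ then have Wronskian at most $e^{-\delta q}$ everywhere. By Lemma 4(i), transfer matrices within a small neighbourhood of the well are at most $e^{\delta q/10}$. At some point there, $|\psi|\ge cq^{-1/2}$. For a suitable $a=O(q^{1/2})$, the Cauchy data of $\tilde\psi-a\psi$ at that point are $O(q^{1/2}e^{-\delta q})$. Variation of constants inside the neighbourhood, and decay outside it, give $\|\tilde\psi-a\psi\|_2\to0$. This contradicts orthonormality.

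### Step 3: a triple crossing

By density and (6), within $o(1)$ of any given point of $J\times G$ there is a point $(E_*,g_*)$ at which three branches cross:
$$\mathcal E_-(g_*,0)=\mathcal E_0(g_*,0)=\mathcal E_+(g_*,0)=E_* .$$
Put $\eta=e^{-2\delta q}$ with $\delta$ small, and let $|g-g_*|,|\theta|\le\eta$. Then $\mathcal E_i=E_*+O(\eta)$, and $H^{(i)}$ has no other spectrum within $\sqrt\eta/2$ of $E_*$.

The zeros of $\Delta$ in $E$ are the eigenvalues of the self-adjoint Floquet operator $H^\circ$ on $[-q/2,q/2]$ with multiplier $e^{i\pi/2}$. We compare it with the separate wells in the manner of [HS]. By the cone property, normalized eigenfunctions of all four operators with eigenvalues in $J$ have Cauchy data $O(e^{-c_1q})$ near the points $\pm t_1q$ and $\pm q/2$. Here $c_1>0$ is independent of $\delta$.

Cutting off the three well eigenfunctions near these points gives orthogonal quasimodes of $H^\circ$ with error $O(e^{-c_1q})$. Conversely, take an eigenfunction of $H^\circ$ with eigenvalue within $\sqrt\eta/4$ of $E_*$, and cut it into three pieces. Each piece solves the equation for the corresponding $H^{(i)}$ up to $O(e^{-c_1q})$. So the eigenfunction lies within $O(e^{-c_1q}/\sqrt\eta)$ of the span of the three quasimodes.

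Hence $H^\circ$ has exactly three eigenvalues within $\sqrt\eta/4$ of $E_*$. If $3\delta<c_1$, they equal $\mathcal E_-,\mathcal E_0,\mathcal E_+$ up to $o(\eta)$. Let $m(g,\theta)$ be the middle one; it is continuous.

Put $\theta_*=c_2\eta$ with $c_2>0$ small and fixed. By (6), for $0\le\theta\le\theta_*$ we have the following.

- At $g=g_*+\eta$, the level $\mathcal E_0$ is lowest, so $m=\mathcal E_-+o(\eta)$. Thus $m(g,\theta_*)<m(g,0)$.
- At $g=g_*-\eta$, the level $\mathcal E_0$ is highest, so $m=\mathcal E_++o(\eta)$. Thus $m(g,\theta_*)>m(g,0)$.

For some intermediate $g$, therefore, $m(g,\theta_*)=m(g,0)$. At this energy $\Delta(0)=\Delta(\theta_*)=0$. By (5),
$$|a_0|+|a_1|=O(e^{-c_0q}\eta^{-2}),$$
which tends to zero if $4\delta<c_0$. This proves the Claim.

### Step 4: irrational frequencies

By the Claim, for each $n$ the set
$$\{g\in G:\ \max_\theta|\Delta(\theta)|<2\text{ for some }q\ge n\text{ and }E\in J\}$$
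is open and dense. By Baire's theorem, fix $g$ in all these sets. For infinitely many $q$ there is then a nondegenerate compact interval $J_q\subset J$ on which $\max_\theta|\Delta|<2$.

Take $\alpha=(1+\varepsilon)/q$. Rescaling $x$ by $q$ turns $q^2H_{\alpha,\theta}$ into
$$-\frac{d^2}{dx^2}+q^2V(qx)+U(x,\theta+\varepsilon x),\qquad U(x,\theta)=q^2W(\theta+x).$$
Proposition 11 applies with $d=1$ and $\omega=1$. For all sufficiently small admissible $\varepsilon$, the spectrum of $H_{\alpha,\theta}$ in $J_q$ is purely absolutely continuous for every $\theta$.

This spectrum is nonempty. Indeed, it is independent of $\theta$, the operators converge in the strong resolvent sense as $\varepsilon\to0$, and $J_q\subset\sigma(H_{1/q,\theta})$. These values of $\alpha$ are irrational and tend to zero as $q\to\infty$. ∎
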